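# Symmetries and Reversors of Polynomial Automorphisms Beyond the Plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the symmetry group of every polynomial automorphism of $\mathbb C^n$ whose first dynamical degree exceeds its second: it is the semidirect product of a finite abelian group and an infinite cyclic group. In $\mathbb C^3$ we treat every automorphism with exponential degree growth, tame or wild. There the finite group is replaced by a linear algebraic group, which is infinite only for two explicit normal forms. It follows that each reversible map of this kind has a reversor of finite order and that, outside the two normal forms, all of its reversors have finite order. The proofs use a valuation at infinity in place of Jung's theorem.

## 1 Introduction

The polynomial maps of $\mathbb C^n$ that have polynomial inverses form a group $\mathcal G_n$. The complexity of $g\in\mathcal G_n$ is measured by its dynamical degrees. The first is $\lambda_1(g)=\lim(\deg g^m)^{1/m}$, and the second, $\lambda_2(g)$, is the growth rate of the degree of the image of a general plane under $g^m$. We call $g$ *nontrivial* if $\lambda_1(g)>1$. For $n=2$ we have $\lambda_2=1$, and the nontrivial maps are the conjugates of compositions of generalized Hénon maps $(x,y)\mapsto(y,f(y)-cx)$; their $\lambda_1$ is an integer [1].

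A *symmetry* of $g$ is an $s\in\mathcal G_n$ that commutes with $g$. A *reversor* is an $R\in\mathcal G_n$ with $R^{-1}gR=g^{-1}$, and $g$ is *reversible* if it has one. The symmetries form a group $\mathrm{Sym}(g)$, and together with the reversors they form a group $\mathrm{Rev}(g)$. We also write
$$B(g)=\{s\in \mathrm{Sym}(g):\ \sup_{k\in\mathbb Z}\deg s^k<\infty\}.$$

For nontrivial planar maps these groups are well understood. Lamy [2] showed that $\mathrm{Sym}(g)$ is a semidirect product of a finite cyclic group and $\mathbb Z$. Gómez and Meiss [3] obtained the normal form $g=s\,h^q$, with $s$ of finite order. They also proved that every reversor has finite order and gave normal forms for the reversible maps. Baake and Roberts [4] treated other fields, and Blanc and Cantat [5] treated centralizers of birational surface maps. The arguments of [2, 3, 4] rest on Jung's decomposition theorem, and [3] ends by asking for an extension to higher dimensions, at least for *tame* maps, the compositions of affine and elementary ones.

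The known results in higher dimensions concern special classes. Bisi [6] studied the *regular* automorphisms of $\mathbb C^3$, those for which $g$ and $g^{-1}$ have disjoint indeterminacy sets. She showed that each symmetry of such a map has an iterate that is an iterate of $g$. Vigny [7] proved that two regular automorphisms of $\mathbb C^n$ with the same forward Julia set share an iterate. Stampfli [8] described the centralizers of unipotent automorphisms of $\mathbb C^3$, and Lamy and Przytycki [9] linearized the finite groups of tame automorphisms of $\mathbb C^3$.

We assume neither regularity nor tameness. Our first result holds in every dimension, and its hypothesis is automatic for nontrivial planar maps.

**Theorem 1.** *Let $g\in\mathcal G_n$, $n\ge2$, satisfy $\lambda_1(g)>\lambda_2(g)$. Then $B(g)$ is a finite abelian group and*
$$\mathrm{Sym}(g)=B(g)\rtimes\langle h\rangle$$
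*for some $h$ of infinite order. In particular $g=s\,h^q$, where $s$ has finite order and commutes with $h$. The order of each element of $B(g)$ divides $p(1)$, where $p\in\mathbb Z[X]$ is the primitive minimal polynomial of $\lambda_1(g)$. If $g$ is real, the real elements of $B(g)$ have order at most two.*

In three dimensions no inequality is needed.

**Theorem 2.** *Let $g\in\mathcal G_3$ be nontrivial. Then $B(g)$ is a linear algebraic group and $\mathrm{Sym}(g)=B(g)\rtimes\langle h\rangle$ for some $h$ of infinite order. The group $B(g)$ is infinite if and only if $g$ is conjugate to one of the maps*

$$\mathbf{S_T}:\quad \big(H_1(x,y),\ H_2(x,y),\ z+u(x,y)\big),$$

$$\mathbf{S_W}:\quad d\circ\big(z^{-a/c}H_1(z^{a/c}x,z^{b/c}y),\ z^{-b/c}H_2(z^{a/c}x,z^{b/c}y),\ z\big),$$

*where*

- *$H=(H_1,H_2)\in\mathcal G_2$ is nontrivial and $u$ is a polynomial;*
- *$a,b\ge0$ and $c\ge1$ are integers for which the components in $\mathbf{S_W}$ are polynomials;*
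- *$d(x,y,z)=(k^ax,k^by,k^{-c}z)$ with $k\in\mathbb C^*$.*

*In both cases $\lambda_1(g)=\lambda_1(H)$ is an integer.*

This leads to a three-dimensional version of the reversor theorem of [3].

**Theorem 3.** *Let $g\in\mathcal G_3$ be nontrivial and reversible.*

1. *Every reversor satisfies $R^2\in B(g)$, and $\mathrm{Rev}(g)/B(g)$ is the infinite dihedral group.*
2. *Unless $g$ is conjugate to $\mathbf{S_T}$ or $\mathbf{S_W}$, every reversor has finite even order.*
3. *In all cases $g=R_1^{-1}R_2$, where $R_1,R_2$ are reversors of the same order $2^k$ and $R_1^2=R_2^2$. If $g$ is real and has a real reversor, they can be chosen real.*

The valuation in our proofs is the eigenvaluation of Dang and Favre [10], which extends that of Favre and Jonsson [11]. Measuring a symmetry by the factor with which it rescales such an object is a standard idea [5, 12]. The main new steps are in §3.1–3.3, where we show that these factors form a cyclic group and that only finitely many symmetries have factor one. We finish with examples, which show that Theorems 2 and 3 do not extend to $\mathbb C^4$, and with two dynamical consequences.

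## 2 Background

Throughout, $A=\mathbb C[x_1,\dots,x_n]$, $K$ is its fraction field, $\partial_i=\partial/\partial x_i$, and $s^*P=P\circ s$.

### 2.1 Degrees

Let $\eta$ be the hyperplane class of $\mathbb P^n$, and for $f\in\mathcal G_n$ let $\eta_f=f^*\eta$. We compute intersection numbers on a smooth projective model of $\mathbb P^n$ on which all the maps involved become morphisms. These numbers do not change when every $f$ is replaced by $f\varphi$ for one fixed $\varphi\in\mathcal G_n$. Each $\eta_f$ is nef and big, and $(\deg f)\eta-\eta_f$ is effective.

Put $\deg_kf=\eta_f^k\eta^{n-k}$. Then $\deg_1f=\deg f$ and $\lambda_k(g)=\lim(\deg_kg^m)^{1/m}\ge1$. For $n=3$ we have $\deg_2f=\deg f^{-1}$, so $\lambda_2(g)=\lambda_1(g^{-1})$. Dang and Favre [10] proved that
$$\lambda_1(g)^2>\lambda_2(g)\quad\Longrightarrow\quad \deg g^m\sim C\lambda_1(g)^m\ \text{ for some }C>0. \tag{1}$$

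Let $\omega$ be a product of $n-2$ nef classes and let $q(\alpha,\beta)=\alpha\beta\omega$. By the Hodge index theorem, $q$ is negative semidefinite on $\alpha^\perp$ whenever $q(\alpha,\alpha)>0$. Decomposing $\beta$ and $\gamma$ along $\alpha$ and $\alpha^\perp$ and using the Cauchy–Schwarz inequality gives the well-known bound
$$(\alpha^2\omega)(\beta\gamma\omega)\le2(\alpha\beta\omega)(\alpha\gamma\omega)\qquad\text{for nef }\alpha,\beta,\gamma. \tag{2}$$

### 2.2 Algebraic Groups of Automorphisms

Let $G\subset\mathcal G_n$ be a subgroup of bounded degree. The polynomials $s^*x_i$, $s\in G$, span a finite-dimensional invariant space $V$. Since $A$ is a quotient of the symmetric algebra of $V$, the Zariski closure of $G$ in $\mathrm{GL}(V)$ still consists of automorphisms of $A$. It is a linear algebraic group of bounded degree, and it commutes with $g$ if $G$ does.

**Lemma 4.** *Suppose that $g^*$ commutes with a nonzero locally nilpotent derivation $\xi$ of $A$. Let $H$ be the birational map that $g$ induces on a variety with function field $K^\xi=\{P\in K:\xi P=0\}$. Then $\lambda_1(g)=\lambda_1(H)\le\lambda_2(g)$.*

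*Proof.* We have $K=K^\xi(z)$ with $\xi z=1$, and $g^*z-z\in K^\xi$. Thus $g$ preserves a fibration by curves and has degree one on the fibers. In this situation the product formula of Dinh and Nguyên [13] reads $\lambda_k(g)=\max(\lambda_k(H),\lambda_{k-1}(H))$, where $\lambda_0(H)=1$ and $\lambda_n(H)$ is omitted. Take $k=1,2$. ∎

### 2.3 The Valuation at Infinity

Suppose that $\lambda=\lambda_1(g)$ satisfies $\lambda^2>\lambda_2(g)$. Fix a nonprincipal ultrafilter on $\mathbb N$. Taking limits in $m$ along it, define
$$\delta(P)=\lim\frac{\deg(P\circ g^m)}{\deg g^m},\qquad \chi(s)=\lim\frac{\deg(sg^m)}{\deg g^m}$$
for nonzero $P\in A$ and $s\in\mathrm{Sym}(g)$, and put $\delta(0)=-\infty$. Then $\delta$ extends to $K$, with $\delta(PQ)=\delta(P)+\delta(Q)$ and $\delta(P+Q)\le\max(\delta(P),\delta(Q))$. It vanishes on $\mathbb C^*$ and is nonnegative on nonzero polynomials. Moreover
$$\max_i\delta(x_i)=1,\qquad \chi(s)=\max_i\delta(s^*x_i)\le\deg s,$$
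and $\chi(g)=\lambda$ by (1).

**Lemma 5.** *For $P\in K$ and $s\in\mathrm{Sym}(g)$,*
$$\delta(\partial_iP)\le\delta(P)+n-1,\qquad \delta(s^*P)=\chi(s)\,\delta(P).$$
*Consequently $\chi:\mathrm{Sym}(g)\to\mathbb R_{>0}$ is a homomorphism and $B(g)\subset\ker\chi$.*

*Proof.* It suffices to consider nonconstant $P\in A$. Put $d=\deg g^m$. The Jacobian of $g^m$ is constant, so the entries of $(Dg^m)^{-1}$ have degree at most $(n-1)d$. The chain rule now gives the first claim.

Let $\beta=\eta_{g^m}$, and let $\alpha$ be the class of a fiber of $P\circ g^m$, viewed as a map to $\mathbb P^1$. Then $\alpha$ is nef and $(\deg P)\beta-\alpha$ is effective. Put $t=\deg(P\circ g^m)/d$ and $c=\alpha-t\beta$, so that $c\,\eta^{n-1}=0$. With $\eta'=\eta_{s^{-1}}$, we claim that
$$c\,\eta'^j\eta^{n-1-j}=o(d),\qquad 0\le j\le n-1 .$$

Assume this for some $j\le n-2$, and let $q$ be the form attached to $\omega=\eta'^j\eta^{n-2-j}$. The numbers $q(\alpha,\alpha)$, $q(\alpha,\beta)$ and $q(\beta,\beta)$ are $O(\deg_2g^m)=o(d^2)$. Hence $q(c,c)=o(d^2)$, while $q(c,\eta)=o(d)$ by assumption. Write $c=v\eta+c_0$ with $q(c_0,\eta)=0$. Then $v=o(d)$ and $q(c_0,c_0)=o(d^2)$. The Cauchy–Schwarz inequality on $\eta^\perp$ gives $q(c,\eta')=o(d)$, which is the claim for $j+1$.

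For $j=n-1$ the claim says that $\deg(P\circ g^ms)=t\deg(g^ms)+o(d)$. Since $g^ms=sg^m$, dividing by $d$ gives $\delta(s^*P)=\chi(s)\delta(P)$. It follows that $\chi$ is a homomorphism. The last assertion follows from $\chi(s)^k\le\deg s^k$ for $k\in\mathbb Z$. ∎

## 3 Symmetric Automorphisms

In §3.1–3.3 we assume that $\lambda=\lambda_1(g)>\lambda_2(g)$, so that §2.3 applies.

### 3.1 Monomials

**Lemma 6.** *The residue field of $\delta$ is $\mathbb C$.*

*Proof.* Otherwise there is a nonconstant $\tau=U/V$, with $U,V\in A$, such that $\delta$ vanishes on $\mathbb C(\tau)^*$. Let $y$ be a coordinate with $\delta(y)=1$, and put $\tau_m=\tau\circ g^m$ and $y_m=y\circ g^m$. Then $\delta$ vanishes on $\mathbb C(\tau_m)^*$, and $\delta(y_m)=\lambda^m$.

Choose $i$ that maximizes $\delta(\partial_i\tau_m)$, and let $x'=(x_j)_{j\ne i}$. The functions $\tau_m,x'$ are algebraically independent. The derivations
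$$\partial_j-\frac{\partial_j\tau_m}{\partial_i\tau_m}\,\partial_i,\qquad j\neq i,$$
act on $\mathbb C(\tau_m)[x']$ as the partial derivatives in $x'$. By Lemma 5 each raises $\delta$ by at most $n-1$. If $Q\in\mathbb C(\tau_m)[x']$ is nonzero of degree at most $D$, then at most $D$ such derivatives turn it into an element of $\mathbb C(\tau_m)^*$. Therefore
$$-(n-1)D\le\delta(Q)\le D. \tag{3}$$

Let $\Psi(\tau_m,y_m,x')=0$ be the irreducible relation among these $n+1$ functions, and let $D$ be its degree in $x'$. Expand it in powers of $y_m$. Two nonzero terms must have the same value of $\delta$, so (3) gives $\lambda^m\le nD$.

For general $a,b\in\mathbb C$ and a general line $\ell\subset\mathbb C^{n-1}$, the polynomial $\Psi(a,b,\cdot)$ has $D$ distinct zeros on $\ell$. The map $(\tau_m,y_m,x')$ is dominant and generically finite onto $\{\Psi=0\}$. So each of these zeros comes from an isolated solution of
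$$(U-aV)\circ g^m=0,\qquad y\circ g^m=b,\qquad x'\in\ell .$$
The number of isolated solutions is at most the intersection number of the corresponding base-point-free systems. Thus $D\le\max(\deg U,\deg V)\deg_2g^m$. Letting $m\to\infty$ gives $\lambda\le\lambda_2(g)$, a contradiction. ∎

Let $L$ be the completion of $K$ for the absolute value $e^{\delta}$. By Lemma 5, the $\partial_i$ and all the $s^*$ extend continuously to $L$. Write $\sigma=g^*$.

The group $\Gamma=\delta(K^*)=\delta(L^*)$ has rank $r\le n$, because elements with rationally independent values are algebraically independent. Since $\lambda\Gamma=\Gamma$, the number $\lambda$ is algebraic, as in [10]. Let $p\in\mathbb Z[X]$ be its primitive minimal polynomial. Both $p(0)$ and $p(1)$ are nonzero.

The next lemma is a formal analogue of the Böttcher coordinate of a Hénon map [14].

**Lemma 7.** *There is a homomorphism $\gamma\mapsto\zeta^\gamma$ from $\Gamma$ to $L^*$ such that $\delta(\zeta^\gamma)=\gamma$ and $s^*\zeta^\gamma\in\mathbb C^*\zeta^{\chi(s)\gamma}$ for every $s\in\mathrm{Sym}(g)$.*

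*Proof.* The ring $\mathbb Z[\sigma]$ acts on the abelian group $L^*$. Let $Z$ be the group of elements that $p(\sigma)$ sends into $\mathbb C^*$. It is stable under every $s^*$.

Let $\mathfrak m=\{e\in L:\delta(e)<0\}$. The logarithm identifies $1+\mathfrak m$ with the additive group $\mathfrak m$. On $\mathfrak m$ we have $p(\sigma)=p(0)(1+\Theta)$ with $\delta(\Theta e)\le\lambda\delta(e)$. The geometric series therefore shows that $p(\sigma)$ is bijective on $1+\mathfrak m$.

For any $P\in L^*$, the element $p(\sigma)P$ has value $p(\lambda)\delta(P)=0$, so it lies in $\mathbb C^*(1+\mathfrak m)$ by Lemma 6. Hence $P(1+\mathfrak m)$ contains exactly one element of $Z$. It follows that $\delta:Z\to\Gamma$ is surjective with kernel $\mathbb C^*$. This extension splits because $\mathbb C^*$ is divisible, and any splitting has the required properties. ∎

By Lemma 6, each nonzero $P\in L$ has a unique *leading monomial* $c\zeta^\gamma$, for which $\delta(P-c\zeta^\gamma)<\delta(P)$. Let $M$ be the closure of the linear span of the $\zeta^\gamma$. It consists of the series $\sum c_\gamma\zeta^\gamma$ with only finitely many terms above any given exponent. Every closed subring of $L$ that contains $M$ is a field, as one sees by factoring out the leading monomial and summing a geometric series.

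**Lemma 8.** $M\ne L$.

*Proof.* Suppose that $M=L$, and let $\gamma_1,\dots,\gamma_r\in\Gamma$ be a basis of $\mathbb Q\Gamma$. If $r<n$, some nonzero $L$-linear combination of the $\partial_i$ kills $\zeta^{\gamma_1},\dots,\zeta^{\gamma_r}$. It then kills all of $M=L$, which is absurd. So $r=n$.

Let $\ell_1,\dots,\ell_n$ be the coordinate forms on $\mathbb Q\Gamma$ for this basis. Define continuous derivations of $L$ by $\theta_j\zeta^\gamma=\ell_j(\gamma)\zeta^\gamma$. They are linearly independent over $L$, and $\theta_j=\sum_i(\theta_jx_i)\partial_i$. Hence $J=\det(\theta_jx_i)\neq0$.

We have $\theta_j\sigma=\sum_ka_{jk}\sigma\theta_k$, where $(a_{jk})$ is the matrix of multiplication by $\lambda$ on $\mathbb Q\Gamma$. Computing $\det(\theta_j\sigma x_i)$ from this identity, and again from the chain rule, gives
$$\det(a_{jk})\,\sigma J=(\det Dg)\,J .$$
Both determinants are nonzero constants, so $\lambda\delta(J)=\delta(J)$. Thus $\delta(J)=0$, and the series $J$ has a nonzero constant term.

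On the other hand, expanding each $x_i$ as a series writes $J$ as a convergent combination of the terms $\det(\ell_j(\beta_i))\,\zeta^{\beta_1+\dots+\beta_n}$ with $\beta_i\in\Gamma$. Such a term vanishes when $\beta_1+\dots+\beta_n=0$. So the constant term of $J$ is zero, a contradiction. ∎

### 3.2 Tails

Let $F$ be a closed subfield of $L$ that contains $M$. For $P\in L$ put
$$\rho(P)=\inf_{a\in F}\delta(P-a).$$
If $P\notin F$ this number is finite. The infimum is then never attained, since the leading monomial of $P-a$ can be added to $a$. In particular $\rho(P)<\delta(P)$ for all $P\ne0$. For $\mu\in\mathbb R$, define the space of *tails*
$$T_\mu=\{P:\rho(P)\le\mu\}\,/\,W_\mu,\qquad W_\mu=\{P:\rho(P)<\mu\}=F+\{e:\delta(e)<\mu\}.$$
This is a complex vector space, and multiplication by $\zeta^\gamma$ identifies it with $T_{\mu+\gamma}$. If $F\neq L$, some $T_\mu$ is nonzero.

The following proof is a several-variable form of Kaplansky's argument on pseudo-convergent sequences [15].

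**Lemma 9.** $\displaystyle\sum_{\mu\in\mathbb R/\Gamma}\dim T_\mu\le n$.

*Proof.* Take $P_1,\dots,P_k\notin F$ such that any two of the numbers $\rho_i=\rho(P_i)$ are either equal or incongruent modulo $\Gamma$, and such that the $P_i$ with a common value $\rho_i$ are independent in $T_{\rho_i}$. Since $K$ is dense in $L$, we may take $P_i\in K$. It suffices to show that they are algebraically independent over $\mathbb C$.

Write $P=(P_1,\dots,P_k)$. For nonzero $Q\in\mathbb C[X_1,\dots,X_k]$, with partial derivatives $Q_i$, we prove by induction on the degree that
$$Q(P)\ne0\qquad\text{and}\qquad\delta(Q_i(P))+\rho_i<\delta(Q(P))\ \text{ for all }i. \tag{4}$$
This is clear for constants. Otherwise $\mu=\max_i\big(\delta(Q_i(P))+\rho_i\big)$ is finite by induction. Applying (4) to the derivatives of $Q$ also gives
$$\delta(Q^{(\alpha)}(P))+\textstyle\sum_i\alpha_i\rho_i<\mu\qquad\text{for every multi-index with }|\alpha|\ge2 .$$

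Let $m_i$ be the leading monomial of $Q_i(P)$ if $i$ attains the maximum $\mu$, and let $m_i=0$ otherwise. Choose $a_i\in F$ with $\delta(P_i-a_i)$ sufficiently close to $\rho_i$. Taylor's formula at $P$ then gives
$$Q(P)=Q(a)+\sum_im_i(P_i-a_i)+e,\qquad\delta(e)<\mu .$$
Thus $Q(P)\equiv\sum m_iP_i$ modulo $W_\mu$. The indices with $m_i\ne0$ satisfy $\rho_i\equiv\mu$ modulo $\Gamma$, so they share one value of $\rho_i$. Hence $\sum m_iP_i$ is nonzero in $T_\mu$. This gives $\delta(Q(P))>\rho(Q(P))=\mu$, which is (4). ∎

**Proposition 10.** *The group $\chi(\mathrm{Sym}(g))$ is infinite cyclic.*

*Proof.* Take $F=M$. For $P\in L$ and $\gamma>\rho(P)$, all $a\in M$ with $\delta(P-a)<\gamma$ have the same coefficient of $\zeta^\gamma$. Call it $c_\gamma(P)$. It is linear in $P$ where defined. For $P\notin M$ put
$$\Sigma(P)=\{\gamma-\rho(P):\ \gamma>\rho(P),\ c_\gamma(P)\ne0\}.$$
This set has finitely many points above any positive number. It is infinite, because the infimum $\rho(P)$ is not attained. So it is a sequence decreasing to $0$. By Lemmas 5 and 7,
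$$\Sigma(\zeta^\gamma P)=\Sigma(P),\qquad\Sigma(s^*P)=\chi(s)\Sigma(P).$$

Choose one $\mu$ in each class of $\mathbb R/\Gamma$, and representatives of a basis of each such $T_\mu$. By Lemmas 8 and 9 this gives a finite nonempty family $P_1,\dots,P_k$. Put $\Sigma=\bigcup\Sigma(P_i)$.

Let $P\notin M$ and $\mu=\rho(P)$. Modulo $W_\mu$, the element $P$ is a linear combination of those $\zeta^{\mu-\rho(P_i)}P_i$ for which $\mu-\rho(P_i)\in\Gamma$. An element of $W_\mu$ has only finitely many nonzero coefficients $c_\gamma$ with $\gamma>\mu$. So all but finitely many points of $\Sigma(P)$ lie in $\Sigma$. Applying this to $P=s^*P_i$, we find that for each symmetry $s$,
$$\chi(s)\,\varepsilon\in\Sigma\qquad\text{for all sufficiently small }\varepsilon\in\Sigma. \tag{5}$$

For $s=g$, property (5) shows that the number of points of $\Sigma$ in $(\varepsilon,\lambda\varepsilon]$ is bounded as $\varepsilon\to0$, say by $N$. If $\chi$ took $N+1$ values in $(1,\lambda]$, then (5) would contradict this bound for small $\varepsilon\in\Sigma$. Thus the image of $\chi$ is a discrete subgroup of $\mathbb R_{>0}$, and it contains $\lambda>1$. ∎

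### 3.3 Symmetries of Finite Order

**Proposition 11.** *If $s\in\ker\chi$ fixes every $\zeta^\gamma$, then $s=\mathrm{id}$.*

*Proof.* Let $\Delta=s^*-1$. Since $s^*$ preserves $\delta$ and fixes leading monomials,
$$\delta(\Delta Q)<\delta(Q)\qquad\text{for all }Q\ne0. \tag{6}$$
Let $F=\{P\in L:\Delta^kP\to0\}$. This set is closed and contains $M$. It is a ring, because
$$\Delta^k(PQ)=\sum_j\binom kj\,\Delta^jP\cdot(s^*)^j\Delta^{k-j}Q ,$$
and so it is a field. It is stable under $\Delta$ and $\sigma^{\pm1}$. We claim that $F=L$.

Suppose not, and consider the tails relative to $F$. The map $\sigma$ identifies $T_\mu$ with $T_{\lambda\mu}$. By Lemma 9 there are $\mu$ with $T_\mu\ne0$ and $j\ge1$ such that $\gamma=(\lambda^j-1)\mu$ lies in $\Gamma$. The $\mathbb C$-linear bijection $\Phi=\zeta^{-\gamma}\sigma^j$ maps $F$ onto $F$, commutes with $\Delta$, and satisfies
$$\delta(\Phi Q)-\mu=\lambda^j(\delta(Q)-\mu). \tag{7}$$
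So $\Phi$ and $\Delta$ are commuting operators on the finite-dimensional space $T_\mu$, and $\Phi$ is invertible there. Let $P\notin F$ represent a common eigenvector, with eigenvalue $\nu\ne0$ for $\Phi$ and $\kappa$ for $\Delta$.

Put $E=\{e\in L:\delta(e)<\mu\}$. By (7), $\Phi-\nu$ is bijective on $E$, with inverse $-\sum_{k\ge0}\nu^{-k-1}\Phi^k$. This inverse preserves $E\cap F$. Since $(\Phi-\nu)P\in F+E$, we may change $P$ by an element of $E$ so that $(\Phi-\nu)P\in F$.

Now write $(\Delta-\kappa)P=a+e$ with $a\in F$ and $e\in E$. Then
$$(\Phi-\nu)e=(\Delta-\kappa)(\Phi-\nu)P-(\Phi-\nu)a\in E\cap F .$$
Hence $e\in F$, and so $(\Delta-\kappa)P\in F$.

If $\kappa=0$, this gives $P\in F$ by the definition of $F$. If $\kappa\ne0$, then $\Delta-\kappa$ is injective on $L$ by (6), and it is surjective on $F$ because $\sum\kappa^{-k-1}\Delta^k$ converges pointwise there. Again $P\in F$. This contradiction proves that $F=L$.

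Thus $\Delta^kP\to0$ for every polynomial $P$. Since $\delta\ge0$ on nonzero polynomials, $\Delta^kP=0$ for large $k$. So $s^*$ is locally unipotent on $A$, and $\xi=\log s^*$ is a locally nilpotent derivation that commutes with $g^*$. As $\lambda_1(g)>\lambda_2(g)$, Lemma 4 forces $\xi=0$. ∎

*Proof of Theorem 1.* For $s\in\ker\chi$, Lemma 7 gives $s^*\zeta^\gamma=\epsilon_s(\gamma)\zeta^\gamma$, where $\epsilon_s$ is a character of $\Gamma$. By Proposition 11 the homomorphism $s\mapsto\epsilon_s$ is injective. Since $s^*$ commutes with $\sigma$, we have $\epsilon_s(\lambda\gamma)=\epsilon_s(\gamma)$, and hence
$$\epsilon_s(\gamma)^{p(1)}=\epsilon_s(p(\lambda)\gamma)=1 .$$
So $\ker\chi$ embeds in the character group of $\Gamma/p(1)\Gamma$. That group is finite, because $\Gamma$ is torsion-free of finite rank. Therefore $\ker\chi=B(g)$ is finite and abelian, with exponent dividing $p(1)$.

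By Proposition 10 we can choose $h$ such that $\chi(h)$ generates the image of $\chi$. This gives the semidirect product. If $g=sh^q$, then $s=gh^{-q}$ commutes with $h$.

Finally, suppose that $g$ and $s\in B(g)$ are real. Conjugation of coefficients then preserves $\delta$ and commutes with $s^*$. For any $P\in K$ with $\delta(P)=\gamma$, the number $\epsilon_s(\gamma)$ is the unique $c$ with $\delta(s^*P-cP)<\gamma$. Comparing $P$ with $\bar P$ shows that $c$ is real. Hence $\epsilon_s^2=1$ and $s^2=\mathrm{id}$. ∎

### 3.4 Three Dimensions

Let $g\in\mathcal G_3$ be nontrivial. If $\lambda_1(g)\ne\lambda_2(g)$, Theorem 1 applies to $g$ or to $g^{-1}$. It remains to treat the case
$$\lambda_1(g)=\lambda_2(g)=\lambda>1,$$
which contains all reversible maps. Here §2.3 applies to both $g$ and $g^{-1}$. It yields two homomorphisms $\chi_+,\chi_-$ on $\mathrm{Sym}(g)$, with $\chi_\pm(g)=\lambda^{\pm1}$. Put $\chi_0=(\chi_+\chi_-)^{-1}$.

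**Lemma 12.** *There is a constant $C$ such that, for all $s\in\mathrm{Sym}(g)$,*
$$\deg s\le C\max\big(\chi_+(s),\chi_-(s),\chi_0(s)\big).$$

*Proof.* Write $d_m=\deg g^m$. By (1), $d_m\asymp\lambda^{|m|}$ for $m\in\mathbb Z$. For $m>0$ put $D_\pm=\eta_{g^{\pm m}}$, $S=\eta_s$ and $I=\eta D_+D_-$. The invariance of intersection numbers gives
$$\eta^2D_\pm=d_{\pm m},\qquad\eta D_\pm^2=d_{\mp m},\qquad D_\pm^2D_\mp=d_{\mp2m},\qquad SD_\pm^2=\deg(sg^{\mp m}).$$
Applying (2) with $\alpha=\eta$, $\beta=D_+$, $\gamma=D_-$, first for $\omega=\eta$ and then for $\omega=D_+$, gives $I\le2d_md_{-m}$ and $d_md_{-2m}\le2d_{-m}I$. So $I\asymp\lambda^{2m}$.

We claim that, along the ultrafilter,
$$\frac{SD_\pm^2}{\eta D_\pm^2}\to\chi_\mp(s),\qquad\frac{SD_+D_-}{I}\to\chi_0(s). \tag{8}$$
The first limit is the definition of $\chi_\mp$. For the second, let $q$ be the form attached to $\omega=\eta$, and write
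$$\eta_{s^{-1}g^{\pm m}}=t_\pm D_\pm+c_\pm,\qquad t_\pm=\deg(s^{-1}g^{\pm m})/d_{\pm m}\to\chi_\pm(s)^{-1}.$$
Composing all maps on the right with $s^{-1}$ shows that $SD_+D_-=q(t_+D_++c_+,\ t_-D_-+c_-)$. We have $q(c_\pm,\eta)=0$. As in Lemma 5, $q(c_\pm,c_\pm)=O(\deg_2g^{\pm m})=O(\lambda^m)$. In the seminorm $\sqrt{-q}$ on $\eta^\perp$, therefore,
$$\|c_\pm\|=O(\lambda^{m/2}),\qquad\|D_\pm-d_{\pm m}\eta\|\le d_{\pm m}.$$
Hence $SD_+D_-=t_+t_-I+O(\lambda^{3m/2})$, which proves (8).

Let $X$ be the maximum in the statement, and let $\alpha=\eta+S/X$. By (8) we can choose $m$, depending on $s$, so that $\alpha D_\pm^2\le3d_{\mp m}$ and $\alpha D_+D_-\le3I$. Inequality (2) with $\omega=\beta=D_\pm$ and $\gamma=D_\mp$ gives
$$(\alpha^2D_\pm)\,d_{\mp2m}\le18\,d_{\mp m}I .$$
So $\alpha^2D_\pm\le C_1\lambda^m$, where $C_1$ depends only on $g$. Using (2) once more,
$$(\alpha^2\eta)\,I\le2(\alpha D_+\eta)(\alpha D_-\eta)\le2(\alpha^2D_+)(\alpha^2D_-)\le2C_1^2\lambda^{2m}.$$
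Thus $\alpha^2\eta$ is bounded independently of $s$. Since $\alpha^2\eta\ge2(\deg s)/X$, the lemma follows. ∎

**Proposition 13.** *For every nontrivial $g\in\mathcal G_3$, the set $B(g)$ is a linear algebraic group. It is normal in $\mathrm{Sym}(g)$, with infinite cyclic quotient, and $g\notin B(g)$.*

*Proof.* By Theorem 1 we may assume that $\lambda_1(g)=\lambda_2(g)=\lambda$. We first show that $\chi_0\equiv1$.

Suppose that $\chi_0(s)\ne1$. Since $\chi_0(g)=1$, the map $(\log\chi_+,\log\chi_-,\log\chi_0)$ sends $\langle g,s\rangle$ onto a lattice in the plane where the three coordinates sum to zero. So some $f\in\langle g,s\rangle$ has $\chi_-(f)<1$ and $\chi_0(f)<1$. Lemma 12, applied to the iterates of $f^{-1}$, gives
$$\lambda_2(f)=\lambda_1(f^{-1})\le\max\big(\chi_-(f)^{-1},\chi_0(f)^{-1}\big)<\chi_+(f)\le\lambda_1(f).$$
Theorem 1 therefore applies to $f$. Since $g\in\mathrm{Sym}(f)$, it gives $g^a=f^b$ with $a,b\ne0$. Then $\chi_0(f)=1$, a contradiction.

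Lemma 12 now reads $\deg s\le C\max(\chi_+(s),\chi_+(s)^{-1})$. So $\ker\chi_+$ has bounded degree and equals $B(g)$. Its Zariski closure consists of symmetries and has bounded degree (§2.2), so $B(g)$ is itself a linear algebraic group.

If $1\le\chi_+(s)\le\lambda$, then $\deg s\le C\lambda$. The valuation $\delta$ takes only finitely many values on the polynomials of degree at most $C\lambda$, since elements with distinct values are linearly independent. As $\chi_+(s)=\max_i\delta(s^*x_i)$, the map $\chi_+$ takes finitely many values in $[1,\lambda]$. Its image is therefore infinite cyclic. ∎

*Proof of Theorem 2.* The semidirect product follows from Proposition 13. The maps $\mathbf{S_T}$ commute with all translations in $z$. The maps $\mathbf{S_W}$ commute with all the scalings $(t^ax,t^by,t^{-c}z)$. So $B(g)$ is infinite in both cases.

Conversely, if $B(g)$ is infinite, it contains a one-parameter algebraic subgroup isomorphic to $\mathbb C^+$ or $\mathbb C^*$.

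Suppose first that it contains $\mathbb C^+$. Stampfli [8] proved that if a nontrivial $\mathbb C^+$-action on $\mathbb C^3$ is not conjugate to an action by translations, then each automorphism that commutes with it lies in an algebraic group. Such an automorphism has iterates of bounded degree. Since $g$ is nontrivial, we can choose coordinates in which $g$ commutes with $z\mapsto z+t$. Then $g=(H(x,y),z+u(x,y))$ with $H\in\mathcal G_2$, and $\lambda_1(H)=\lambda_1(g)$ by Lemma 4. This is $\mathbf{S_T}$.

Suppose next that it contains $\mathbb C^*$. Every algebraic $\mathbb C^*$-action on $\mathbb C^3$ is linearizable [16]. So we may assume that $g^*$ preserves a grading of $A$ by integer weights on $x,y,z$, not all zero. After reversing all signs if necessary, there are two cases.

In the first case all weights are nonnegative and at most one is zero. The degree-zero part $A_0$ is then $\mathbb C$ or a polynomial ring in one coordinate, and $g^*$ is affine on it. Each graded piece is a free $A_0$-module of finite rank, on which $g^*$ acts semilinearly. Hence $\deg g^m=O(m)$, which is excluded.

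In the second case exactly one weight is negative, so the weights are $(a,b,-c)$ with $a,b\ge0$ and $c\geq1$. The polynomial $g^*z$ has negative weight, so it is divisible by $z$. It is also irreducible, so $g^*z=k^{-c}z$ for some $k\in\mathbb C^*$. Let $d$ be as in the theorem. Then $d^{-1}g$ preserves $z$ and restricts to an automorphism $H$ of the plane $z=1$. Homogeneity recovers $d^{-1}g$ from $H$ by the formula in $\mathbf{S_W}$. Since $d$ commutes with $g$, the same formula for the iterates gives
$$\deg H^m\le\deg g^m\le\big(1+\max(a,b)/c\big)\deg H^m .$$
So $\lambda_1(H)=\lambda_1(g)$. In both normal forms this number is an integer by [1]. ∎

## 4 Reversible Automorphisms

### 4.1 Finite-Order Reversors

*Proof of Theorem 3.* Conjugation by a reversor $R$ preserves $\mathrm{Sym}(g)$ and $B(g)$. It inverts the image of $g$ in $\mathrm{Sym}(g)/B(g)\simeq\mathbb Z$, and this image is nonzero. So it acts on $\mathbb Z$ as $-1$. It also fixes the symmetry $R^2$, and hence $R^2\in B(g)$. This proves statement 1.

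Odd powers of a reversor are reversors, and the identity is not one. So a reversor of finite order has even order. Statement 2 now follows from statement 1 and Theorem 2.

For statement 3, note that $\langle R\rangle$ has bounded degree by statement 1. Let $G$ be its Zariski closure or, in the real case, the group of real points of that closure. Then $G$ is an abelian Lie group with finitely many components. Its identity component $G_0$ is divisible. It lies in the Zariski closure of $\langle R^2\rangle$, so it consists of symmetries.

Choose $j\ge1$ with $R^j\in G_0$, and then $v\in G_0$ with $v^j=R^{-j}$. The map $Rv$ is a reversor of finite order, and a suitable odd power $R_1$ of it has order $2^k$. Put $R_2=R_1g$. This is a reversor, and $R_2^2=R_1^2$ because $gR_1g=R_1$. Since both have even order, they have the same order. ∎

### 4.2 Normal Forms for Tame Maps

For tame maps, the class suggested in [3], the two reversors can be linearized. The result is the counterpart of the planar normal form with two affine reversors.

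**Corollary 14.** *Let $g\in\mathcal G_3$ be nontrivial and tame, with a tame reversor. Unless $g$ is conjugate to $\mathbf{S_T}$ or $\mathbf{S_W}$, it is conjugate to*
$$L_1^{-1}\,\varphi^{-1}L_2\,\varphi,$$
*where $\varphi$ is tame, $L_1$ and $L_2$ are diagonal linear maps of the same finite even order, and $L_1^2=\varphi^{-1}L_2^2\varphi$.*

*Proof.* Let $R$ be the tame reversor. By Theorem 3, the tame reversors $R$ and $Rg$ have finite even order, and they have the same square. Each tame automorphism of $\mathbb C^3$ of finite order is conjugate, by a tame map, to a linear one [9], and hence to a diagonal one. Apply this to the two factors in $g=R^{-1}(Rg)$. ∎

## 5 Examples

**Example 5.1.** Let $g\in\mathcal G_n$ be regular, and suppose that $g^{-1}$ has a single point of indeterminacy. Then $\lambda_k(g)=(\deg g^{-1})^{n-k}$ for $k\ge1$ [17], so Theorem 1 applies. For $n=3$, every regular map or its inverse is of this type. Theorem 1 thus contains Bisi's result quoted in §1.

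**Example 5.2.** Let $g(x,y,z)=(y,z,x+yz^2)$. The degrees of the coordinates along a forward orbit satisfy $d_{m+1}=2d_m+d_{m-1}$. Along a backward orbit they satisfy $d_{m+1}=d_m+2d_{m-1}$. So $\lambda_1=1+\sqrt2$ and $\lambda_2=2$. Since $\lambda_1$ is irrational, $g$ is not conjugate to a regular map. Here $p=X^2-2X-1$ and $p(1)=-2$, so every symmetry of finite order has order at most two. The bound is attained by $-\mathrm{id}$.

**Example 5.3.** The map
$$g(x,y,z)=\big(y,\ z,\ yz+a(y+z)+b-x\big)$$
is reversed by $(x,y,z)\mapsto(z,y,x)$. For $a=b=0$ it is the Fibonacci trace map. Its degrees satisfy the Fibonacci recurrence, so $\lambda_1$ is the golden mean. This is not an integer. Hence, for all $a$ and $b$, the group $\mathrm{Sym}(g)$ is virtually cyclic and every polynomial reversor, tame or wild, has finite order.

**Example 5.4.** Let $H(x,y)=(y,f(y)-x)$ with $\deg f\ge2$. This map is reversed by $t(x,y)=(y,x)$.

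The product $H\times\mathrm{id}\in\mathcal G_3$ has $\lambda_1=\lambda_2$. Its group $B$ is infinite, and $(x,y,z)\mapsto(y,x,z+1)$ is a reversor of infinite order. So the inequality in Theorem 1 must be strict, and the exceptions in Theorem 3 do occur.

The product $H\times H\in\mathcal G_4$ has the symmetries $H^i\times H^j$, whose degrees are unbounded under iteration unless $i=j=0$. It is reversed by $R(v,w)=(tw,Htv)$, and $R^2=H^{-1}\times H$ is nontrivial. So the structure given in Theorem 2 and in statement 1 of Theorem 3 fails in dimension four.

## 6 Dynamics

An orbit of $g$ is *symmetric* if some reversor maps it to itself. The orbit of a fixed point of a reversor is symmetric. By Smith theory [18], a homeomorphism of Euclidean space whose order is a power of two has a fixed point. Theorem 3 therefore shows that every nontrivial reversible $g\in\mathcal G_3$ has a symmetric orbit. This orbit can be taken real when $g$ is real and has a real reversor.

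Periodic orbits also give a test for the exceptional normal forms. A connected group of symmetries fixes every isolated fixed point of every iterate of $g$. Suppose that $g\in\mathcal G_3$ is nontrivial and that these points are Zariski dense. Then $B(g)$ is finite, and every reversor has finite order.

## 7 Conclusions

The planar description of the symmetry group holds in every dimension when $\lambda_1>\lambda_2$. In $\mathbb C^3$ it holds for all nontrivial maps, with a finite but not necessarily abelian group $B(g)$, except for the two normal forms $\mathbf{S_T}$ and $\mathbf{S_W}$. The finiteness of the order of reversors extends to $\mathbb C^3$ with the same exceptions, and some reversor always has finite order.

Two features of the planar theory are not recovered here. We do not know whether a real reversor of finite order of a nontrivial map of $\mathbb R^3$ must have order two or four. And in the absence of Jung's theorem, we have no explicit form for the root $h$ or for wild reversors.
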